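\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb}
\usepackage{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{coro}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\def\CC{{\mathbb{C}}}
\def\PP{{\mathbb{P}}}
\def\QQ{{\mathbb{Q}}}
\def\FF{{\mathbb{F}}}
\def\cA{{\mathcal{A}}}
\def\cJ{{\mathcal{J}}}
\def\cP{{\mathcal{P}}}
\def\cQ{{\mathcal{Q}}}
\def\fn{{\mathfrak{n}}}
\def\fj{{\mathfrak{j}}}
\def\fv{{\mathfrak{v}}}
\def\inv{{\mathrm{inv}}}
\def\ev{{\mathrm{ev}}}
\DeclareMathOperator{\pt}{pt}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Ann}{Ann}

\begin{document}

\title[Birational geometry of products of two surfaces]{Quantum nilpotents and birational geometry \\ of products of two surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

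\begin{abstract}
We prove that over a field of characteristic zero, the product of two irrational surfaces is irrational, even when both factors are stably rational. It follows that a surface over a quadratic extension is rational as soon as its Weil restriction is. For two minimal geometrically rational surfaces of degree at most four, we also show that the birational class of the product determines the direct sum and the tensor product of the Galois representations on their primitive Picard groups. These representations are read off from the nilradical of the big quantum cohomology ring.
\end{abstract}

\maketitle

\section{Introduction}

Over a field $k$ that is not algebraically closed, a rational variety can have an irrational surface as a factor. Beauville, Colliot-Th\'el\`ene, Sansuc and Swinnerton-Dyer \cite{bcss} found irrational surfaces $S$ such that $S\times\PP^3$ is rational, and Shepherd-Barron \cite{sb} showed that for these surfaces $S\times\PP^2$ is already rational (see \cite{tz} for recent progress on quartic del Pezzo surfaces). So a rational product of two surfaces can have one irrational factor. Can it have two? To our knowledge this was open even for the square of the surface $y^2+3z^2=x^3-2$ over $\QQ$.

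The question only has content for surfaces on which the usual stable birational invariants vanish. Such surfaces include conic bundles with four singular fibers, which are out of reach of rigidity theorems for products like that of \cite{pu}. Moreover the product is a geometrically rational fourfold with no transcendental cohomology, so Hodge theory gives no information.

\medskip
We use the big quantum cohomology ring at a general Galois invariant parameter, as in the theory of atoms \cite{kkpy}. For a variety of dimension at most two, the fourth power of the nilradical of this ring is zero. On the other hand, each minimal geometrically rational surface of degree at most four has nilpotent divisor classes with nonzero square. The main point is that on the product of two such surfaces, these classes stay nilpotent along \emph{all} invariant deformations of the quantum product, including those that mix the two factors.

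For a geometrically rational surface $S$, let $\rho(S)$ be its Picard number over $k$. Let $V(S)\subset\Pic(S_{\bar k})\otimes\CC$ be the orthogonal complement of the Galois invariant classes. It is a Galois representation of dimension $10-K_S^2-\rho(S)$.

\begin{theorem}\label{main}
Let $S_1$ and $S_2$ be smooth projective geometrically integral surfaces over a field $k$ of characteristic zero.
\begin{enumerate}
\item If $S_1\times S_2$ is rational over $k$, then $S_1$ or $S_2$ is rational over $k$.
\item Suppose that $S_1$ and $S_2$ are geometrically rational and minimal, with $K_{S_i}^2\le 4$. Let $T_1$ and $T_2$ be minimal surfaces such that $T_1\times T_2$ is birational to $S_1\times S_2$ over $k$. Then $T_1$ and $T_2$ are geometrically rational with $K_{T_i}^2\le 4$, and there are isomorphisms of Galois representations
$$V(T_1)\oplus V(T_2)\simeq V(S_1)\oplus V(S_2),\qquad V(T_1)\otimes V(T_2)\simeq V(S_1)\otimes V(S_2).$$
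\end{enumerate}
\end{theorem}

\begin{remark}
Taking dimensions in (2), we see that the function field of $S_1\times S_2$ determines the unordered pair of integers $K_{S_i}^2+\rho(S_i)$. Taking $T_2=S_2$, we get a cancellation statement: if $T_1\times S_2$ is birational to $S_1\times S_2$, then $V(T_1)\simeq V(S_1)$. By \cite{sb}, this fails when the common factor is $\PP^2$.
\end{remark}

\begin{coro}\label{weil}
Let $K/k$ be a quadratic extension in characteristic zero. A smooth projective geometrically integral surface $S$ over $K$ is $K$-rational if and only if its Weil restriction $R_{K/k}S$ is $k$-rational.
\end{coro}

\begin{coro}\label{equiv}
Let a finite group $G$ act on two complex rational surfaces $S_1$ and $S_2$, both $G$-minimal with $K_{S_i}^2\le 4$. Then $S_1\times S_2$ is not equivariantly birational to $\PP^4$, for any regular action of $G$ on $\PP^4$.
\end{coro}

Our argument uses the classification of surfaces to control the blow-up centers. It says nothing about products of three or more surfaces.

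\subsection*{Relation to earlier work}
We rely on Iritani's blow-up formula \cite{ir1,ir2}. The idea of combining it with weak factorization and a symmetry group, Galois groups included, is due to Katzarkov, Kontsevich, Pantev and Yu \cite{kkpy}. The closest results on products that we know of concern $Y\times\PP^1$, for $Y$ a complex cubic or Gushel--Mukai threefold \cite{gx,cckkm}. They use exponents of the quantum connection. We only need the algebra structure, as do Cai \cite{cai} and Cavenaghi, Katzarkov, Pomerleano and Zhang \cite{ckpz} in dimension three. The latter authors also compute the powers of the radical of a local factor, for conic bundles.

To make Gromov--Witten invariants with primitive insertions vanish, we use deformation invariance and monodromy, as is done in \cite{bgmp,bfgmp}. In \cite{bgmp}, deformation invariance also serves to prove that an atom does not split in the big quantum cohomology, by comparison with a rational member of the family. Here the monodromy gives relations in the small quantum ring, and we propagate them to the big one by a Hamiltonian flow on the spectral cover. That the ideal of this cover is closed under the Poisson bracket is due to Hertling, Manin and Teleman \cite{hmt}.

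\section{Surfaces of small degree}

Until Section \ref{final}, $k$ is a finitely generated subfield of $\CC$, with algebraic closure $\bar k\subset\CC$ and Galois group $\Gamma=\Gal(\bar k/k)$. We write $H^\bullet(X)$ for $H^\bullet(X_\CC,\CC)$.

\subsection{Invariant and primitive cohomology}
We recall the classification of minimal surfaces over $k$ and the rationality criterion \cite{isk1,isk2}, \cite[Section III.2]{ko}.

\begin{theorem}\label{isk}
Let $S$ be a minimal smooth projective geometrically integral surface over $k$. Then either $K_S$ is nef, or $S$ is a del Pezzo surface with $\rho(S)=1$, or $S$ is a conic bundle over a smooth curve and $\rho(S)=2$. If $S$ is geometrically rational, has a $k$-point and satisfies $K_S^2\ge 5$, then $S$ is rational.
\end{theorem}

We say that $S$ has \emph{small degree} if it is geometrically rational and minimal, with $K_S^2\le 4$. In this case there is an orthogonal decomposition
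$$H^\bullet(S)=H^\bullet(S)^{\inv}\oplus V(S),$$
where $H^\bullet(S)^{\inv}=H^\bullet(S)^\Gamma$ has dimension $3$ or $4$. We call $V(S)$ the \emph{primitive} part.

\subsection{The Weyl group}
The image of $\Gamma$ can be quite small, but the Gromov--Witten invariants always have a large group of symmetries.

\begin{lemma}\label{weyl}
Let $S$ have small degree. Its Gromov--Witten invariants are preserved by a group $W$ of isometries which is trivial on $H^\bullet(S)^{\inv}$, and acts on $V(S)$ as a Weyl group of type $D_r$ with $r\ge 4$, $E_6$, $E_7$ or $E_8$.

In particular there is no nonzero $W$-invariant linear or cubic form on $V(S)$, and every $W$-invariant quadratic form is a multiple of the intersection form.
\end{lemma}

\begin{proof}
Consider the blow-up of the complex plane at general points, with line class $L$ and exceptional classes $E_i$. Its Gromov--Witten invariants are preserved by permutations of the points and by quadratic Cremona transformations \cite[Section 5.1]{gp}. These act as the reflections in the roots $E_i-E_j$ and $L-E_i-E_j-E_l$.

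If $\rho(S)=1$, then $S_\CC$ deforms to such a blow-up at $9-K_S^2\in\{5,6,7,8\}$ points, and $V(S)=K_S^\perp$. The reflections generate the Weyl group of type $D_5$, $E_6$, $E_7$ or $E_8$.

If $\rho(S)=2$, then $S$ is a conic bundle with $r=8-K_S^2\ge 4$ singular geometric fibers, and $V(S)=\langle K_S,f\rangle^\perp$, where $f$ is the class of a fiber. Contracting one component in each singular fiber of $S_\CC$ gives a Hirzebruch surface $\FF_e$. Changing one of these choices changes the parity of $e$, so we may take $e$ odd. Then $\FF_e$ deforms to $\FF_1$, and $S_\CC$ deforms to the blow-up of the plane at $r+1$ general points, with $f=L-E_0$. The roots $E_i-E_j$ and $\pm(L-E_0-E_i-E_j)$, for distinct $i,j\in\{1,\dots,r\}$, form a system of type $D_r$ spanning $V(S)$.

Each of these Weyl groups has one basic invariant of degree two, and the others have degree at least four \cite[Section 3.7]{hum}. This gives the last assertion.
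\end{proof}

\subsection{Some stably rational examples}
Let $P\in k[x]$ be an irreducible cubic whose discriminant $a$ is not a square. The equation $y^2-az^2=P(x)$ defines a minimal conic bundle $S$ with four singular geometric fibers. It is irrational \cite{bcss}, and $S\times\PP^2$ is rational \cite{sb}. By Theorem \ref{main}, the product of any two such surfaces is a stably rational fourfold which is not rational. For instance, this applies over $\QQ$ to the fourfold
$$y_1^2+3z_1^2=x_1^3-2,\qquad y_2^2+3z_2^2=x_2^3-2.$$

\section{The quantum cohomology ring at an invariant parameter}

\subsection{Definition}
Let $X$ be a smooth projective integral $k$-scheme, not necessarily geometrically connected. Let $A(X)\subset H^\bullet(X)$ be the span of the algebraic classes. We only consider varieties on which $A(X)$ is also the span of the Hodge classes. This holds in dimension at most two. By weak factorization and the blow-up formula in cohomology, it also holds for geometrically rational fourfolds.

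The Poincar\'e pairing is then nondegenerate on $A(X)$. The group $\Gamma$ acts on $A(X)$ through a finite quotient. It preserves the Gromov--Witten invariants with algebraic insertions, since these are degrees of algebraic cycles on moduli stacks defined over $k$.

We identify two effective curve classes when they have the same degree on every $\Gamma$-invariant divisor class, and denote by $\CC[[Q]]$ the resulting Novikov ring. As there is an invariant ample class, only finitely many classes get identified with a given one. The ring $\CC[[Q]]$ is a local domain. For a formal parameter $\tau$ in $A(X)$, the big quantum product
$$(a\star_\tau a',a'')=\sum_{\beta,n}\frac{Q^\beta}{n!}\langle a,a',a'',\tau,\dots,\tau\rangle_{0,n+3,\beta}$$
preserves $A(X)$, and $\gamma(a\star_\tau a')=\gamma a\star_{\gamma\tau}\gamma a'$ for $\gamma\in\Gamma$.

Now let $\tau$ be the general element of $A(X)^\Gamma$, with formal variables as coordinates. Let $F_X$ be the subfield of the fraction field of $\CC[[Q,\tau]]$ generated over $\CC$ by the structure constants of $\star_\tau$. We set
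$$\cQ(X)=(A(X)\otimes F_X,\star_\tau).$$
This is a finite commutative $F_X$-algebra with an action of $\Gamma$. Note that the parameter is invariant, but we keep all the algebraic classes. We denote the nilradical by $\fn(X)$. Since the characteristic is zero, its formation commutes with field extensions.

\begin{remark}\label{regular}
The algebra $\cQ(X)$ only depends on $X_\CC$ and on the image of $\Gamma$ in $GL(A(X))$. This image does not change when $k$ is replaced by the function field of a geometrically integral variety. For the same reason, a minimal surface stays minimal over such a field.
\end{remark}

\subsection{Blow-ups}
Let $\iota\colon Z\hookrightarrow X$ be a smooth integral closed $k$-subscheme of codimension $c\ge 2$, with normal bundle $N$. Let $\varphi\colon\tilde X\to X$ be its blow-up, with exceptional divisor $D$. The Novikov variables of $\tilde X$ and $Z$ are mapped to $\CC[q^{\pm 1/(c-1)}][[Q]]$ by
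$$\tilde Q^{\beta}\mapsto Q^{\varphi_*\beta}q^{-D\cdot\beta},\qquad Q_Z^{d}\mapsto Q^{\iota_*d}q^{-c_1(N)\cdot d/(c-1)}.$$
We use the blow-up formula in the following form.

\begin{theorem}[\cite{ir1,ir2,kkpy}]\label{iritani}
There is an invertible $\Gamma$-equivariant formal change of variables
$$A(\tilde X)\to A(X)\oplus A(Z)^{\oplus(c-1)},\qquad \tilde\tau\mapsto(\tau,\varsigma_0,\dots,\varsigma_{c-2}),$$
with components in $\CC[q^{\pm 1/(c-1)}][[Q,\tilde\tau]]$, whose differential is an isomorphism of algebras
$$(A(\tilde X),\star_{\tilde\tau})\simeq (A(X),\star_\tau)\times\prod_{j=0}^{c-2}(A(Z),\star_{\varsigma_j}).$$
At $Q=\tilde\tau=0$, the components of $\tau$ and of the $\varsigma_j$ in $H^2$ do not depend on $q$.
\end{theorem}

Over $\CC$ this is \cite[Theorem 1.1, Corollary 1.2, Theorem 5.18]{ir1}, restricted to Hodge classes by \cite[Corollary 11]{ir2}. Over $k$, it is the blow-up relation on which the atoms of \cite[Sections 4--5]{kkpy} are built; see also \cite[Section 6.1]{ckk} for finite groups. The geometric components of $Z$ are treated simultaneously, the exceptional lines over all of them receiving the same variable $q$. Equivariance holds for the reason given in \cite[Proposition 8]{ir2}. The change of variables is uniquely reconstructed from the Gromov--Witten invariants of $X$ and $Z$, and from initial conditions built out of pull-backs, push-forwards and Chern classes of $N$. All these commute with $\Gamma$.

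\begin{prop}\label{blowup}
For suitable embeddings of the coefficient fields of the factors into a common field, there is a $\Gamma$-equivariant isomorphism of algebras
$$\cQ(\tilde X)\simeq\cQ(X)\times\cQ(Z)^{c-1}.$$
\end{prop}

\begin{proof}
We restrict Theorem \ref{iritani} to $\tilde\tau\in A(\tilde X)^\Gamma$. By equivariance, the change of variables stays invertible between the invariant subspaces, and its differential on $A(\tilde X)$ commutes with $\Gamma$. The algebras are now defined over the domain
$$O=\CC[q^{\pm 1/(c-1)}][[Q,\tilde\tau]]=\CC[q^{\pm 1/(c-1)}][[Q,t,t_0,\dots,t_{c-2}]].$$
Here $t=\tau-\tau^\circ$ and $t_j=\varsigma_j-\varsigma_j^\circ$, where $\circ$ denotes the value at $Q=\tilde\tau=0$. It remains to check that for each factor, the ring generated by the structure constants injects into $O$. For $\tilde X$ this is clear, because its invariant divisor classes are spanned by $D$ and by those of $X$.

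Consider a factor $Z$, with invariant parameter $\varsigma$. Let $\varsigma'$ be the part of $\varsigma$ of cohomological degree at least four. By the unit, divisor and dimension axioms, the structure constants belong to the ring of series
$$\sum_d Q_Z^d\,e^{\varsigma\cdot d}f_d(\varsigma'),$$
where the $f_d$ are polynomials. In the image of such a series, the coefficient of $Q^\beta$ is a finite sum
$$\sum_{\iota_*d=\beta}u_d\,e^{t_j\cdot d}f_d\big((\varsigma_j^\circ)'+t_j'\big),$$
where each $u_d$ is a nonzero monomial in $q^{\pm1/(c-1)}$. The linear forms $t_j\cdot d$ are pairwise distinct, by our identification of curve classes. So their exponentials are linearly independent, and the image vanishes only if all the $f_d$ do. The same argument applies to $X$.
\end{proof}

\subsection{Quantum multiplication by a primitive class}
Let $S$ be a surface of small degree, and write $H=H^\bullet(S)$ and $V=V(S)$. It will be important to let the parameter leave the invariant subspace. So we take $\tau=\tau_0+v$, with $\tau_0$ general in $H^{\inv}$ and $v$ general in $V$. Let $\fv\subset\CC[[Q,\tau_0,v]]$ be the ideal generated by the coordinates of $v$.

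\begin{lemma}\label{primitive}
There are a class $h\in H^{\inv}[[Q,\tau_0]]$ and a linear map $\lambda\colon H^{\inv}\to\CC[[Q,\tau_0]]$ such that, for $x,y\in V$ and $a\in H^{\inv}$,
$$x\star_\tau y\equiv (x,y)\,h \pmod{\fv V+\fv^2H},\qquad a\star_\tau x\equiv\lambda(a)\,x\pmod{\fv H}.$$
\end{lemma}

\begin{proof}
The group $W$ of Lemma \ref{weyl} fixes $\tau_0$. It also fixes the Novikov variables, since it fixes the invariant divisor classes. Hence, for $a,a'\in H^{\inv}$, the expressions
$$(a\star_{\tau_0}x,a'),\qquad (x\star_{\tau_0}y,a),\qquad (x\star_{\tau_0}y,w),\qquad \frac{d}{dt}\Big|_{t=0}(x\star_{\tau_0+tw}y,a)$$
are $W$-invariant symmetric multilinear forms in the variables $x,y,w\in V$. The first is linear and the last two are trilinear, so they vanish. The second is a multiple $\lambda(a)(x,y)$ of the intersection form. Defining $h$ by $(h,a)=\lambda(a)$, we get both congruences.
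\end{proof}

\subsection{Nilpotents in dimension at most two}

\begin{prop}\label{centers}
If $\dim Z\le 2$, then $\fn(Z)^4=0$.
\end{prop}

\begin{proof}
Let $k'$ be the field of constants of $Z$. Then $\cQ(Z)$ is a product of copies of the algebra attached to $Z$ as a $k'$-variety. So we may assume that $Z$ is geometrically connected. For a point the algebra is a field, and for a curve it has dimension two. For a surface, Proposition \ref{blowup} shows that blowing up a closed point does not change the nilradical. We may therefore assume that $Z$ is a minimal surface, and go through Theorem \ref{isk}.

If $K_Z$ is nef, unmarked genus zero stable maps of class $\beta\ne 0$ have virtual dimension $-1-K_Z\cdot\beta<0$. The quantum product is then the cup product, and $\fn(Z)^3=0$.

If $Z$ is geometrically rational with $K_Z^2\ge 5$, it becomes rational over $k(Z)$. By Remark \ref{regular} and Proposition \ref{blowup}, we are reduced to $\PP^2$. Its small quantum ring is generically semisimple, so $\fn(Z)=0$.

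In the two remaining cases, we show that $\cQ(Z)=B\oplus V$, where
\begin{equation}\label{shape}
B \text{ is a subalgebra},\quad \dim B\le 4,\quad B \text{ acts on } V \text{ by scalars},\quad V\star V\star V=0.
\end{equation}
This is enough. Indeed, if $\fn_B$ is the nilradical of $B$, we get $\fn(Z)=\fn_B\oplus V$, with $\fn_B\star V=0$ and $\fn_B^4=0$. In both cases $B$ is spanned by the invariant classes, and $V$ is its orthogonal complement.

Suppose that $Z$ has small degree. We apply Lemma \ref{primitive} with $v=0$. Given $x$ in an orthonormal basis of $V$, choose another vector $y$ of this basis. Then $h\star x=y\star(y\star x)=0$, and (\ref{shape}) follows.

Finally, suppose that $Z$ is a conic bundle over a curve of positive genus. Let $e_j+e_j'$ be the singular geometric fibers and $f$ the fiber class. The invariant divisor classes are spanned by $K_Z$ and $f$, and $V$ is spanned by the classes $x_j=e_j-e_j'$. Every genus zero stable map lands in a fiber. If $-K_Z\cdot\beta\ge 2$, a nonzero invariant of class $\beta$ needs a point insertion. Placing this point on a smooth fiber, we see that $\beta$ is a multiple of $f$, so $x_j\cdot\beta=0$. Thus only the $(-1)$-curves $e_j$ and $e_j'$ contribute to products with $x_j$. They all have the same weight $\kappa=Q^{e_j}e^{\tau\cdot e_j}$. For an invariant divisor class $a$ we find
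$$x_i\star x_j=-4\delta_{ij}(\pt-\kappa f),\qquad a\star x_j=-2\kappa\,(a\cdot e_j)\,x_j,\qquad \pt\star\, x_j=0.$$
Since $a\cdot e_j$ is independent of $j$ and $f\cdot e_j=0$, this gives (\ref{shape}).
\end{proof}

\subsection{Two birational invariants of fourfolds}
Let $X$ be a geometrically rational smooth projective fourfold. Let $\fj\subset\fn(X)$ be the ideal generated by the elements $a-\gamma a$, for $a\in\fn(X)$ and $\gamma\in\Gamma$. For $i=1,2$ we set
$$P^i(X)=\fj^i\big/\big(\fj^i\cap\Ann(\fj^{4-i})\big).$$
This is a representation of a finite quotient of $\Gamma$ over a field containing $\CC$. We identify it with the complex representation that has the same character.

\begin{prop}\label{invariant}
The representations $P^1(X)$ and $P^2(X)$ are birational invariants of $X$ over $k$.
\end{prop}

\begin{proof}
The definition makes sense for any finite commutative algebra with an action of $\Gamma$ through a finite quotient. It commutes with field extensions and takes products of algebras to direct sums. It gives zero when the fourth power of the nilradical vanishes. By Propositions \ref{blowup} and \ref{centers}, $P^i(X)$ is therefore unchanged by blowing up a smooth center. We conclude by weak factorization, which holds over any field of characteristic zero with projective intermediate varieties \cite{akmw}.
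\end{proof}

\section{A deformation of the small quantum product}

Let $X=S_1\times S_2$, where each $S_i$ either has small degree or is $\PP^2$. We write $H=H^\bullet(X)$, $V_i=V(S_i)$ and $V=V_1\oplus V_2$, so that $H^2(X)=H^2(X)^\Gamma\oplus V$. The ring $H$ is generated by $H^2(X)$.

The invariant part of $H$ contains $(V_1\otimes V_2)^\Gamma$, which is nonzero for instance for the square of a surface of small degree. So the K\"unneth formula for quantum rings does not compute $\cQ(X)$, and we need to deform away from the small quantum product.

Let $s=u+v$ be the general element of $H^2(X)$, with $u$ invariant and $v\in V$. Let $b$ be the general element of $H^\Gamma$. Their coordinates are formal variables, and we set
$$R=\CC[[Q,u,v,b]],\qquad \cA=\big(H\otimes R[[\epsilon]],\ \star_{s+\epsilon b}\big),\qquad \cA_0=\cA/\epsilon\cA.$$
The group $\Gamma$ acts on $\cA$ by ring automorphisms, through its actions on $H$ and on the coordinates of $v$. Let $\fv\subset R$ be the ideal generated by these coordinates. We denote by $\cJ\subset\cA$ and $J\subset\cA_0$ the ideals generated by $\fv$ and $V$. Both are finitely generated.

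When $S_i$ has small degree, we choose an orthonormal basis $x_1,\dots,x_r$ of $V_i$ for the intersection form of $S_i$, and put
$$h_i=\frac1r\sum_{j=1}^r x_j\star x_j\in\cJ^2.$$
This element does not depend on the basis, so it is $\Gamma$-invariant.

\subsection{The small quantum ring}

\begin{lemma}\label{small}
If $S_1$ and $S_2$ both have small degree, then:
\begin{enumerate}
\item the $\cA_0$-module $J^2/\fv J$ is generated by $V_1\star V_2$, $h_1$ and $h_2$;
\item the $R$-module $J^4/\fv J^3$ is generated by $h_1\star h_2$;
\item $J^5=\fv J^4$.
\end{enumerate}
If one of the factors is $\PP^2$, then $J^3=\fv J^2$.
\end{lemma}

\begin{proof}
By the product formula \cite{beh} and the divisor axiom, $\cA_0$ is the tensor product over $R$ of the quantum rings of $S_1$ and $S_2$, taken at the two components of $s$. If $S_i$ has small degree, Lemma \ref{primitive} gives
$$x\star y\equiv(x,y)\,h_i\pmod{\fv J}\qquad\text{for }x,y\in V_i.$$
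For distinct vectors $x,y$ of an orthonormal basis of $V_i$, we deduce that
$$h_i\star x\equiv y\star(y\star x)\equiv 0\pmod{\fv J^2}.$$
Hence $V_i\star V_i\star V_i\subset\fv J^2$.

The $\cA_0$-module $J^n/\fv J^{n-1}$ is generated by products of $n$ elements of $V_1\cup V_2$, and we have just seen that such a product vanishes if three of its factors lie in the same $V_i$. This proves (1), (3) and the last assertion. It also shows that $h_1\star h_2$ generates $J^4/\fv J^3$ over $\cA_0$.

By (3), $V$ kills this generator. By the second congruence of Lemma \ref{primitive}, a class $a\in H^\bullet(S_i)^{\inv}$ multiplies it by the scalar $\lambda(a)\in R$. These classes generate $\cA_0$ over $R$, which proves (2).
\end{proof}

\subsection{Triviality of the deformation}
The next statement is the key to the proof. The isomorphism it provides is not $R$-linear in general: it mixes the parameters with the cohomology classes.

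\begin{prop}\label{flow}
There is a $\Gamma$-equivariant ring isomorphism $\cA\simeq\cA_0[[\epsilon]]$ that sends $\epsilon$ to $\epsilon$ and is the identity modulo $\epsilon$.
\end{prop}

\begin{proof}
Write $s=\sum s_a\phi_a$ in a basis of $H^2(X)$. Consider the polynomial ring $\cP=R[[\epsilon]][p_a,p_\epsilon]$, with the Poisson bracket
$$\{f,g\}=\sum_a\Big(\frac{\partial f}{\partial p_a}\frac{\partial g}{\partial s_a}-\frac{\partial f}{\partial s_a}\frac{\partial g}{\partial p_a}\Big)+\frac{\partial f}{\partial p_\epsilon}\frac{\partial g}{\partial\epsilon}-\frac{\partial f}{\partial\epsilon}\frac{\partial g}{\partial p_\epsilon}.$$
We let $\Gamma$ act on the $p_a$ as it acts on the $\phi_a$, and trivially on $p_\epsilon$. It preserves the bracket. Let $\ev\colon\cP\to\cA$ be the morphism of $R[[\epsilon]]$-algebras with $\ev(p_a)=\phi_a$ and $\ev(p_\epsilon)=b$. It is $\Gamma$-equivariant. Since $H^2(X)$ generates $H$ for the cup product, Nakayama's lemma shows that $\ev$ is already surjective on $R[[\epsilon]][p_a]$.

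Let $I$ be the kernel of $\ev$. We check that $\{I,I\}\subset I$, as in \cite{hmt}. By flatness of the quantum connection, the operators
$$D_a=z\frac{\partial}{\partial s_a}+\phi_a\star,\qquad D_\epsilon=z\frac{\partial}{\partial\epsilon}+b\,\star$$
on $\cA[z]/(z^2)$ commute. For $f\in\cP$, let $\hat f$ be the operator obtained by writing the coefficients on the left and replacing each $p$ by the corresponding $D$. Then
$$\hat f(1)\equiv\ev(f)\pmod z,\qquad [\hat f,\hat g]=z\,\widehat{\{f,g\}}.$$
Take $f,g\in I$. As $\ev$ is surjective, there are $f_1,g_1\in\cP$ such that $\hat f-z\hat f_1$ and $\hat g-z\hat g_1$ both kill $1$. So does their commutator, which is $z\,\widehat{\{f,g\}}$. Thus $\{f,g\}\in I$.

Now choose $g\in R[[\epsilon]][p_a]$ with $\ev(g)=b$. Averaging over the finite image of $\Gamma$, we can take $g$ invariant. Since $p_\epsilon-g\in I$, the derivation $\{p_\epsilon-g,\cdot\}$ preserves $I$. It induces a derivation $\delta$ of $\cA$ which commutes with $\Gamma$ and satisfies $\delta(\epsilon)=1$. The Taylor map
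$$\cA\to\cA_0[[\epsilon]],\qquad a\mapsto\sum_{n\ge 0}\big(\delta^n(a)\bmod\epsilon\big)\frac{\epsilon^n}{n!}$$
is an equivariant ring homomorphism. It sends $\epsilon$ to $\epsilon$ and is the identity modulo $\epsilon$. Both rings are $\epsilon$-adically complete and have no $\epsilon$-torsion, so it is an isomorphism.
\end{proof}

\begin{coro}\label{deformed}
All the assertions of Lemma \ref{small} remain true when $\cA_0$, $J$ and $R$ are replaced by $\cA$, $\cJ$ and $R[[\epsilon]]$.
\end{coro}

\begin{proof}
We first observe that $\cJ$ is the ideal generated by the elements $a-\gamma a$, for $a\in\cA$ and $\gamma\in\Gamma$. Indeed, as $V^\Gamma=0$, the classes in $V$ and the coordinates of $v$ are linear combinations of such elements. Conversely, $\cA/\cJ$ is generated over $\CC[[Q,u,b,\epsilon]]$ by invariant divisor classes, so $\Gamma$ acts trivially on it.

In the same way, the elements $a-\gamma a$ of $\cA_0[[\epsilon]]$ generate the ideal $J\cdot\cA_0[[\epsilon]]=J[[\epsilon]]$. The isomorphism of Proposition \ref{flow} is equivariant, so it maps $\cJ^n$ onto $J^n[[\epsilon]]$ for all $n$. Therefore $\cJ^n\cap\epsilon\cA=\epsilon\cJ^n$, and reduction modulo $\epsilon$ identifies $\cJ^n/\epsilon\cJ^n$ with $J^n$.

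It follows that the module $M_n=\cJ^n/\fv\cJ^{n-1}$ satisfies
$$M_n/\epsilon M_n=J^n/\fv J^{n-1}.$$
It is finitely generated over $\cA$, hence over $R[[\epsilon]]$, and Nakayama's lemma concludes the proof.
\end{proof}

\begin{prop}\label{computation}
If $S_1$ and $S_2$ both have small degree, then
$$P^1(X)\simeq V_1\oplus V_2,\qquad P^2(X)\simeq (V_1\otimes V_2)\oplus\CC^2,$$
with the trivial action on $\CC^2$. If one of the factors is $\PP^2$, then $P^1(X)=0$.
\end{prop}

\begin{proof}
Let $F$ be the fraction field of $\CC[[Q,u,b,\epsilon]]$, and let $\cQ=(\cA/\fv\cA)\otimes F$. For $\tau$ general in $H^\Gamma$, the substitution $\tau=u+\epsilon b$ embeds $\CC[[Q,\tau]]$ into $\CC[[Q,u,b,\epsilon]]$. So $\cQ$ is a scalar extension of $\cQ(X)$, and we can compute $P^i(X)$ in $\cQ$.

By Corollary \ref{deformed}, the image of $\cJ$ in $\cQ$ generates a nilpotent ideal, namely $V\star\cQ$. This ideal contains all the elements $a-\gamma a$. On the other hand, $V$ is spanned by the elements $x-\gamma x$ with $x\in V$, and we now know that these $x$ are nilpotent. Hence $\fj=V\star\cQ$. If one of the factors is $\PP^2$, Corollary \ref{deformed} gives $\fj^3=0$, so $P^1(X)=0$.

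Suppose that both factors have small degree. By Corollary \ref{deformed} again, $\fj^4$ is spanned over $F$ by $h_1\star h_2$. This element is nonzero, because its constant term is the point class. So $\cQ$ acts on the line $\fj^4$ through an algebra homomorphism $\chi\colon\cQ\to F$. Then $(\ker\chi)\star\fj^i$ annihilates $\fj^{4-i}$, which means that $\cQ$ also acts on $P^i(X)$ through $\chi$. Generators of the ideal $\fj^i$ therefore span $P^i(X)$ over $F$. We obtain equivariant surjections
$$V\otimes F\to P^1(X),\qquad \big((V_1\otimes V_2)\oplus\CC h_1\oplus\CC h_2\big)\otimes F\to P^2(X).$$

To see that they are injective, consider the pairing $(a,a')\mapsto\int_X a\star a'$. We take it between $V$ and $(V_1\star h_2)\oplus(h_1\star V_2)\subset\fj^3$, and between $(V_1\star V_2)\oplus\CC h_1\oplus\CC h_2\subset\fj^2$ and itself. In the bases induced by bases of $V_1$ and $V_2$, both matrices have entries in $\CC[[Q,u,b,\epsilon]]$. Their constant terms are computed with the cup product, for which $h_i$ is the pull-back of the point class of $S_i$. The first constant term is the direct sum of the intersection forms of $V_1$ and $V_2$. The second is the direct sum of their tensor product and a hyperbolic plane. Both are invertible, so both surjections are isomorphisms.
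\end{proof}

\subsection{Comparison of two products}\label{final}
We now allow $k$ to be any field of characteristic zero.

\begin{proof}[Proof of Theorem \ref{main}]
We start with (2). The surfaces $T_i$ are geometrically unirational, hence geometrically rational by Castelnuovo's theorem. The four surfaces and the birational map are defined over a finitely generated subfield of $k$. After enlarging this subfield, its Galois group acts on the four geometric Picard groups with the same image as that of $k$. So we may assume that $k$ is a finitely generated subfield of $\CC$.

Suppose that $K_{T_i}^2\ge 5$ for some $i$. For each such $i$, we extend scalars to the function field of $T_i$. By Remark \ref{regular} all four surfaces stay minimal, and by Theorem \ref{isk} we can now replace $T_i$ by $\PP^2$. Proposition \ref{computation} then gives $P^1(T_1\times T_2)=0$ and $P^1(S_1\times S_2)\ne 0$. This contradicts Proposition \ref{invariant}.

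Thus $T_1$ and $T_2$ have small degree. The two isomorphisms follow from Propositions \ref{invariant} and \ref{computation}, after cancelling the summand $\CC^2$.

For (1), suppose that $S_1\times S_2$ is rational. Each $S_i$ is then unirational over $k$. So it is geometrically rational, and its $k$-points are dense. Replace $S_1$ and $S_2$ by minimal models. If neither is rational, both have small degree by Theorem \ref{isk}, which is valid over any field of characteristic zero. This contradicts (2) for $T_1=T_2=\PP^2$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{weil}]
Weil restriction preserves open immersions and takes $\mathbb{A}^2_K$ to $\mathbb{A}^4_k$. So $R_{K/k}S$ is rational when $S$ is. Conversely, $(R_{K/k}S)_K\simeq S\times S^\sigma$, where $S^\sigma$ is the conjugate surface. If this product is rational, then $S$ or $S^\sigma$ is rational by Theorem \ref{main}. Conjugating, both are.
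\end{proof}

\begin{proof}[Proof of Corollary \ref{equiv}]
Choose a Galois extension $L/k$ with group $G$ and $\CC\subset k$, and twist all varieties by it. The twists of $S_1$ and $S_2$ are minimal over $k$, with $K^2\le 4$. An equivariant birational map to $\PP^4$ would make their product birational to a Severi--Brauer fourfold $Y$. Over $k(Y)$ the two surfaces are still minimal, and their product is rational. This contradicts Theorem \ref{main}(2).
\end{proof}

\end{document}
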